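# Exponentially many deformation types on a simply connected symplectic four-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a simply connected symplectic 4-manifold can be the canonical symplectic manifold of arbitrarily many deformation types of surfaces of general type. Their number can grow exponentially in $K^2$. We also show that $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the deformation types of simply connected surfaces, and does so on a class of surfaces whose symplectic types it preserves. The proof attaches to each plane dessin d'enfant a $\mathbb Q$-Gorenstein smoothing of an abelian cover with singularities $\frac14(1,1)$.

## 1. Introduction

Let $X$ be a smooth complex projective surface with $K_X$ ample. By Moser's theorem, all Kähler forms in the class $c_1(K_X)$ are symplectomorphic. They define the *canonical symplectic structure* of $X$, which is a deformation invariant. We ask how many deformation types can share this structure.

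### Previous results

- Manetti [M2] found arbitrarily many deformation types of diffeomorphic surfaces, and Catanese [C] proved that they are canonically symplectomorphic. These surfaces are not simply connected, and [C] leaves the simply connected case open.
- Catanese and Wajnryb [CW] found arbitrarily many deformation types of diffeomorphic simply connected surfaces. Their number is at most linear in $K^2$. Whether they are symplectomorphic is asked in [CLW].
- Akhmedov, Auroux and Katzarkov [AAK], building on [AK], recently proved that the two types of Horikawa surfaces with $K^2=16r$ are canonically symplectomorphic. This gives **two** deformation types on a simply connected symplectic manifold. To my knowledge no larger number was known.
- Even if one fixes only a simply connected homeomorphism type, the best lower bound I know for the number of deformation types is Manetti's $y^{(\log y)/5}$, where $y=K^2$ [M1].
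- The absolute Galois group acts faithfully on the irreducible components of the moduli space of surfaces of general type (Easton–Vakil [EV]), and on its connected components (Bauer–Catanese–Grunewald [BCG]). The second result uses surfaces with infinite fundamental group.

### New results

**Theorem A.** *There is $\varepsilon>0$ with the following property. For every sufficiently large $y$, there are at least $e^{\varepsilon y}$ simply connected surfaces with ample canonical class and $K^2\le y$ which are all canonically symplectomorphic and pairwise not deformation equivalent.*

This also improves the bounds above for diffeomorphism types and homeomorphism types.

**Theorem B.** *For every $\sigma\ne1$ in $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ there is a simply connected surface $X$ over $\overline{\mathbb Q}$, with ample canonical class, such that $X^\sigma$ is canonically symplectomorphic to $X$ but not deformation equivalent to $X$.*

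Both follow from one construction. A *Belyi map* will mean a map $f:\mathbb P^1\to\mathbb P^1$ of degree $n\geq 1$ that is unramified outside $0,1,\infty$. Two Belyi maps are isomorphic if they differ by an automorphism of the source. Each is isomorphic to one defined over $\overline{\mathbb Q}$.

The map $f$ is determined by the divisors $Z_1=f^*0$, $Z_2=f^*1$, $Z_3=f^*\infty$. Their multiplicities form the *passport* $\lambda=(\lambda_1,\lambda_2,\lambda_3)$, a triple of partitions of $n$ with $n+2$ parts in total.

**Theorem C.** *Let $\lambda$ be a passport of degree $n$ with largest part $m$. To each Belyi map $f$ over $\overline{\mathbb Q}$ with passport $\lambda$ one can attach a smooth projective surface $X_f$ over $\overline{\mathbb Q}$ so that:*

1. *$X_f$ is simply connected, $K_{X_f}$ is ample, and $K_{X_f}^2\le C(m)\,n$, where $C(m)$ depends only on $m$;*
2. *all the $X_f$ are canonically symplectomorphic;*
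3. *$X_f$ and $X_{f'}$ are deformation equivalent if and only if $f\cong f'$;*
4. *$(X_f)^\sigma$ is deformation equivalent to $X_{f^\sigma}$ for every $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$.*

### Method

We start from the idea of Lee [Le]. A bidouble cover whose three branch curves lie in a pencil has singularities $\frac14(1,1)$ over the base points. Moving the third curve out of the pencil gives a $\mathbb Q$-Gorenstein smoothing, even when the obstruction space is nonzero. Whether the curve can move is an incidence question, which in [Le] is decided by the Cayley–Bacharach theorem.

We build an irreducible family of such singular covers in which the third curve can move only when three binary forms, with root multiplicities $\lambda_1,\lambda_2,\lambda_3$, are linearly dependent. Such triples of forms are exactly the Belyi maps.

The same local model was used earlier by Manetti [M2]. From him we also take the strategy of adding many ample branch divisors to control deformations and degenerations (see also [FP]). Encoding arithmetic data in a branch divisor follows [EV]. We obtain simple connectivity by using different primes as branching orders. We obtain the linear bound on $K^2$ by keeping the covering group bounded as $n$ grows.

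## 2. Quoted results

A *canonical surface* is a projective surface with at most rational double points and ample canonical class. We use standard facts on klt singularities, canonical models and simultaneous resolution from [KM], and the following results.

**(F1)** (Catanese [C, §1].) Let $\mathcal X,\mathcal X'\subset\mathbb P^r\times\Delta$ be $\mathbb Q$-Gorenstein smoothings, over a disc, of surfaces with cyclic quotient singularities. Suppose that their central fibres are projectively equivalent to two fibres of an equisingular projective family over a disc. Then the smooth fibres of $\mathcal X$ and $\mathcal X'$, with their Fubini–Study forms, are symplectomorphic.

**(F2)** (Nori [N, Prop. 3.27], special case.) Let $D'+R$ be a simple normal crossing divisor on a smooth projective surface $Y$. If every component of $D'$ has positive self-intersection, then the kernel of $\pi_1(Y\setminus(D'\cup R))\to\pi_1(Y\setminus R)$ is abelian.

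**(F3)** (Griffiths [La, §7.3].) If $\mathcal E$ is a globally generated vector bundle and $L$ is an ample line bundle on a smooth projective variety, then $H^1(K\otimes\mathcal E\otimes\det\mathcal E\otimes L)=0$.

**(F4)** (Reider [R].) On a smooth projective surface, $K+4A+B$ is very ample whenever $A$ is an ample divisor and $B$ is a nef divisor.

**(F5)** (Hartshorne [H].) The punctured spectrum of a local ring of depth at least 2 is connected.

Fix the passport $\lambda$ of some Belyi map. The notation $O_m(\cdot)$ means that the implied constant depends only on $m$.

## 3. The base surfaces

### 3.1. Nine sections

Let $S$ be the negative section of the Hirzebruch surface $\mathbb F_n$. Its complement is the total space of $\mathcal O_{\mathbb P^1}(n)$. We identify sections disjoint from $S$ with binary forms of degree $n$.

Take forms $P_1,P_2,P_3,V,W$ of degree $n$, where $P_i$ has root multiplicities $\lambda_i$. Put $Q_i=V-P_i$, and suppose that
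$$W=\xi_iP_i+\eta_iQ_i\qquad(i=1,2,3)$$
with nonzero constants $\xi_i,\eta_i$. Consider the nine sections
$$u=0,\qquad v=V,\qquad w=W,\qquad a_i=P_i,\qquad b_i=\eta_iQ_i .$$
The pairs $\{u,a_i\}$ and $\{w,b_i\}$ meet over the zeros of $P_i$. The pairs $\{v,a_i\}$ and $\{u,b_i\}$ meet over the zeros of $Q_i$. Call these intersections *prescribed*.

Choose also a point $x_s\in\mathbb P^1$ for each of the nine sections $s$. The points $x_s$ and the zeros of the $P_i$ and $Q_i$ are the *marked points*. The arrangement is *admissible* if the following open conditions hold.

- **(A1)** Every difference of two of the nine sections, other than $\pm(a_i-u)$ and $\pm(w-b_i)$, has $n$ simple zeros.
- **(A2)** The $4n+11$ marked points are distinct, and only the prescribed intersections occur over them.
- **(A3)** No three sections have a common point, except possibly $u,v,w$.

We use two kinds of arrangements. In the first, the $P_i$ and $V$ are unconstrained, $W=2V$, and $\xi_i=\eta_i=2$. In the second, we fix a Belyi map $f$ with passport $\lambda$ and let $\Pi_f$ be the two-dimensional space of forms defining it. We then require $\operatorname{div}P_i=Z_i$ and $V,W\in\Pi_f$.

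**Lemma 1.** *For every $f$ there is an admissible arrangement that is of both kinds.*

*Proof.* Put $W=2V$ and $b_i=2V-2P_i$. Up to nonzero scalars, the differences of sections are as follows, where $i\ne j$.

| Pairs | Difference |
|---|---|
| $uv,\ uw,\ vw$ | $V$ |
| $ua_i,\ wb_i$ | $P_i$ |
| $va_i,\ ub_i$ | $P_i-V$ |
| $wa_i$ | $P_i-2V$ |
| $vb_i$ | $2P_i-V$ |
| $a_ib_i$ | $3P_i-2V$ |
| $a_ia_j,\ b_ib_j$ | $P_i-P_j$ |
| $a_ib_j$ | $P_i+2P_j-2V$ |

As formal combinations of $P_1,P_2,P_3,V$, these expressions are pairwise non-proportional, counting $\pm(P_i-P_j)$ once. They therefore remain so for a general quadruple in $\Pi_f^4$. Since $GL(\Pi_f)$ is transitive on triples of distinct lines, we can choose such a quadruple with $\operatorname{div}P_i=Z_i$.

Non-proportional elements of $\Pi_f$ have no common zero. An element not proportional to any $P_i$ has simple zeros. Outside the first row of the table, two pairs with proportional differences are disjoint. So (A1)–(A3) hold for general points $x_s$. ∎

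### 3.2. Blowing up

Start from an admissible arrangement. At each prescribed intersection, of contact order $k$, blow up $k$ times to separate the two sections. For each of the nine sections $s$, also blow up the point of $s$ over $x_s$, and call the exceptional curve $E_s$. Let $Y$ be the resulting surface and $F$ the fibre class. Strict transforms keep their names.

Each marked fibre is a reduced chain of smooth rational curves. It consists of a *root*, which meets $S$, and one or two *arms* of length at most $m$. The *depth* $j(E)$ of a component $E$ is its distance from the root.

Let $R=\sum_\nu C_\nu$ be the sum of $S$, the nine sections, and all components of the marked fibres. It has simple normal crossings outside $u\cap v\cap w$. Its components generate the unimodular lattice $\Lambda=\operatorname{Pic}Y$, and their intersection matrix depends only on $\lambda$.

The *type* of a marked point records which of the following it is: a zero of $P_i$ of multiplicity $k$, a zero of $Q_i$, or the point $x_s$. The indices $i,k,s$ are part of the type.

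We partition the $C_\nu$ into *colours*. Each of the ten sections has its own colour. Two vertical components have the same colour if they occupy the same position in fibres of the same type. Here the position is either "root" or a given depth in the arm belonging to given sections. There are $O_m(1)$ colours. The sum $R_c$ of the curves of colour $c$ is a smooth divisor.

**Definition.** A *$\lambda$-surface* is a smooth projective rational surface of Picard number $\operatorname{rk}\Lambda$, together with distinct smooth rational curves $C_\nu$ that have the intersection matrix above.

By unimodularity, the $C_\nu$ identify the Picard group of any $\lambda$-surface with $\Lambda$. By adjunction, this identification respects the canonical class $K$.

**Lemma 2.** *On a $\lambda$-surface, $|F|$ defines a ruling whose reducible fibres are exactly the marked ones. Let $Z_i$ be the divisor on its base formed by the marked points of type "zero of $P_i$", with their multiplicities. If $u\cap v\cap w=\emptyset$, then $Z_1,Z_2,Z_3$ are the fibres over $0,1,\infty$ of a Belyi map.*

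*Proof.* The marked chains are disjoint, connected, reduced members of $|F|$, and $K\cdot F=-2$. So they are fibres of a ruling. The Picard number shows that there are no other reducible fibres.

Contracting the arms gives $\mathbb F_n$, with negative section $S$ and nine sections disjoint from it. Two sections that meet the tip of an arm of length $k$ acquire contact of order at least $k$. Their total intersection number in $\mathbb F_n$ is $n$. Hence
$$\operatorname{div}(a_i-u)=\operatorname{div}(w-b_i)=Z_i,\qquad \operatorname{div}(v-a_i)=\operatorname{div}(b_i-u).$$
So for each $i$, both $v-u$ and $w-u$ lie in the span of $a_i-u$ and $v-a_i$.

Suppose $v-u$ and $w-u$ were proportional. Then $u,v,w$ would share a point of $\mathbb F_n$. This point is not blown up, because $u\cdot v=n$ on both surfaces. That contradicts the hypothesis.

Thus $v-u$ and $w-u$ span a pencil containing all three forms $a_i-u$. The disjoint divisors $Z_i$ are therefore fibres of a map of degree $n$. They have $n+2$ points in total, so by Riemann–Hurwitz there is no other ramification. ∎

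### 3.3. A uniform ample class

Call a class in $\Lambda\otimes\mathbb Q$ *$k$-bounded* if it can be written as
$$aS+bF+\sum_Ec_EE,\qquad |a|,|c_E|\le k,\quad |b|\le kn,$$
where $E$ runs over the components of the marked fibres.

We have $K=-2S-(n+2)F+\sum j(E)E$. Each of the nine sections has class $S+nF-\sum j(E)E$, summed over the arms that it meets. So $K$ and all the $R_c$ are $O_m(1)$-bounded.

**Lemma 3.** *Put $a=24(m+1)$ and*
$$A_0=aS+(a+2)nF+\sum_E6\,(m+1-j(E))^2E .$$
*On every $\lambda$-surface, $kA_0+M$ is ample for every $k>0$ and every $k$-bounded class $M$. Moreover $A_0^2=O_m(n)$.*

*Proof.* We may take $k=1$. Since the marked fibres are reduced,
$$\Big(\sum c_{E'}E'\Big)\cdot E=\sum_{E'\text{ adjacent to }E}(c_{E'}-c_E).$$
Thus $A_0\cdot E$ is at least $18$ at the tip of an arm and equals $12$ elsewhere on an arm. At a root it is at least $a-12(2m+1)=12$. The same formula gives $|M\cdot E|\le5$. Also
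$$(A_0+M)\cdot S>-(a+1)n+(a+1)n=0 .$$

The class $A_0+M$ is a combination of $S$, $F$ and the $E$ with positive coefficients. Every other irreducible curve meets $S$ or $F$ positively. So $A_0+M$ is effective and positive on all curves, and it is ample by Nakai's criterion.

Finally, there are $O_m(n)$ curves $E$. The numbers $A_0\cdot E$ and $A_0\cdot F$ are $O_m(1)$, and $A_0\cdot S=O_m(n)$. Hence $A_0^2=O_m(n)$. ∎

## 4. The covers

### 4.1. The group and the branch classes

Assign the prime 2 to the three colours $u,v,w$. Assign to every other colour its own prime $p\ge7$. For all these primes put $U_p=0$.

Next, for each class $U$ that is either $0$ or one of the $R_c$, choose five further primes $p\geq7$ and put $U_p=U$. Call these primes *spare*. We use the smallest available primes, so all of them are $O_m(1)$.

For each chosen prime $p$ we define a vector space $G_p$ over $\mathbb Z/p$, and a *block* of labels $\alpha$ with vectors $g_\alpha\in G_p$. The block consists of the colours assigned to $p$ and some *auxiliary* labels.

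- For $p=2$, let $G_2=(\mathbb Z/2)^4$ and $g_u=e_1$, $g_v=e_2$, $g_w=e_1+e_2$. The auxiliary vectors are the eight vectors with last coordinate 1.
- For $p\ge7$, let $G_p=(\mathbb Z/p)^2$. The colour, if there is one, has vector $(0,1)$. The six auxiliary vectors are
$$(1,0),\ (1,1),\ (-2,-1);\qquad(1,-1),\ (1,-2),\ (-2,3).$$

Any two vectors in a block are linearly independent. For $p\geq 7$ this holds because the doubled slopes $0,2,1,-2,-4,-3$ are distinct modulo $p$.

Put $G=\prod G_p$, so that $|G|=O_m(1)$. Let $p_\alpha$ be the order of $g_\alpha$. For a character $\chi$ of $G$, define $\chi_\alpha\in\{0,\dots,p_\alpha-1\}$ by $\chi(g_\alpha)=\exp(2\pi i\chi_\alpha/p_\alpha)$. Then
$$\sum_{\alpha\text{ auxiliary}}\chi_\alpha/p_\alpha\ \ge\ 2\qquad\text{for all }\chi\ne1. \tag{1}$$
Indeed, a nontrivial character of $G_2$ is nontrivial on at least four auxiliary vectors. For $p\geq7$, each displayed triple spans $G_p$ and has sum zero, so it contributes at least 1 when $\chi|_{G_p}\neq1$.

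For each $p$, choose four curves $B_1,\dots,B_4$ among $E_{a_1},E_{a_2},E_{a_3},E_{b_1},E_{b_2}$ whose fibres contain no curve of a colour assigned to $p$. Use the same choice for all spare primes. Then:

$(*)$ *The $B_j$, together with all curves whose colour is assigned to $p$, are linearly independent in $\Lambda/p\Lambda$.*

To see this, note that a set of vertical components omitting at least one component of each fibre is part of a basis of $\Lambda$. A single section is separated from the $B_j$ by intersecting with $F$. For $p=2$, intersect with $E_u,E_v,E_w$.

Let $d=\dim G_p$. Number the auxiliary labels of the block $1,\dots,d+4$ so that $g_5,\dots,g_{d+4}$ is a basis of $G_p$. Set
$$M_1=B_1+pU_p,\qquad M_j=B_j\quad(j=2,3,4).$$
Define $M_5,\dots,M_{d+4}$ as the combinations of the $B_j$ and of the $R_c$ in the block, with coefficients in $\{0,\dots,p-1\}$, for which
$$\sum_{c\text{ in the block}}g_c\otimes R_c+\sum_{j=1}^{d+4}g_j\otimes M_j=0 \tag{2}$$
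holds formally modulo $p$. All the $M_\alpha$ are $O_m(1)$-bounded.

Let $A=A_0+\ell F$ with $\ell\ge0$, and let $N$ be a positive multiple of all the chosen primes. Define classes
$$D_c=R_c\ \ (c\text{ a colour}),\qquad D_\alpha=NA+M_\alpha\ \ (\alpha\text{ auxiliary}),$$
$$L_\chi=\sum_\alpha\frac{\chi_\alpha}{p_\alpha}D_\alpha,\qquad \Theta=K+\sum_\alpha\Big(1-\frac1{p_\alpha}\Big)D_\alpha .$$
The $D_\alpha$ are formal integer combinations of $F$ and the $R_c$. By (2), so are the $L_\chi$.

We choose $N=O_m(1)$, independently of $\ell$, so that the following classes are ample on every $\lambda$-surface:
$$D_\alpha-K-4A\ \ (\alpha\text{ auxiliary}),\qquad \Theta-A, \tag{3}$$
$$L_\chi,\qquad L_\chi-D_\alpha,\qquad L_\chi-7K-24A\qquad(\chi\ne1,\text{ all }\alpha). \tag{4}$$
This is possible by Lemma 3. Indeed, by (1), each of these classes has the form $kA+M$, where $k\ge N-24$ and $M$ is an $O_m(1)$-bounded class independent of $N$ and $\ell$.

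The positive integer $\kappa=|G|\,\Theta\cdot F$ is $O_m(1)$ and does not depend on $\ell$. We now fix $\ell=2\kappa+1$. Then
$$2\kappa^2<|G|\,\Theta^2\le C(m)\,n. \tag{5}$$
The first inequality follows from $\Theta^2\ge\Theta\cdot A\ge\ell\,\Theta\cdot F$. For the second, $\Theta$ is $k$-bounded for some $k=O_m(1)$. So $kA_0-\Theta$ is ample, and $\Theta^2\le k^2A_0^2$.

All these choices depend only on $\lambda$, and they are fixed from now on.

### 4.2. Covers and their local structure

**Definition.** A *$\lambda$-cover* is a normal $G$-cover $\pi:X\to Y$ of a $\lambda$-surface with reduced branch divisor $D=\sum D_\alpha$, such that:

- the local monodromy along $D_\alpha$ is $g_\alpha$;
- $D_c=R_c$ for each colour $c$;
- $D_\alpha\in|NA+M_\alpha|$ for each auxiliary label $\alpha$.

It is *good* if $X$ has at most rational double points.

Any such reduced divisor $D$ defines a $\lambda$-cover, with $\pi_*\mathcal O_X=\bigoplus_\chi L_\chi^{-1}$ [P]. The multiplication is given by the equations of the $D_\alpha$, through the identities
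$$L_\chi+L_\psi-L_{\chi\psi}=\sum_\alpha\big\lfloor(\chi_\alpha+\psi_\alpha)/p_\alpha\big\rfloor D_\alpha .$$
This construction works in families and commutes with base change. Since $K_X\sim_{\mathbb Q}\pi^*\Theta$, the class $K_X$ is ample and $K_X^2=|G|\Theta^2$.

**Lemma 4.** *Let $X\to Y$ be a $\lambda$-cover and $y\in Y$. Put $J=\{\alpha:y\in D_\alpha\}$, and let $h_\alpha$ be a local equation of $D_\alpha$.*

*(a) If $\bigoplus_{\alpha\in J}\langle g_\alpha\rangle\to G$ is injective, then near each point over $y$ the surface $X$ is given analytically by $z_\alpha^{p_\alpha}=h_\alpha$, $\alpha\in J$. In particular, $X$ is smooth over the simple normal crossing locus of $D$ when the $D_\alpha$ are smooth.*

*(b) If $J=\{u,v,w\}$ and these curves are pairwise transverse at $y$, then the points over $y$ have type $\frac14(1,1)$.*

*(c) If the cover is good, then (a) applies at every point. In particular $u\cap v\cap w=\emptyset$.*

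*Proof.* (a) The equations define a complete intersection with isolated singularities, which is therefore normal. It has the same monodromy as the local piece of $X$, and a normal cover is determined by its monodromy.

(b) Locally this is the bidouble cover branched along three concurrent lines. It is the quotient of $z_1^2+z_2^2=z_3^2$ by $-1$, which is $\frac14(1,1)$; see [Le, Lemma 2.1].

(c) The pair $(Y,\sum(1-1/p_\alpha)D_\alpha)$ is klt by [KM, 5.20]. Blowing up $y$ gives $\sum_{\alpha\in J}(1-1/p_\alpha)<2$.

Suppose the map in (a) is not injective. Then $J$ contains three labels from one block. The inequality forces this to be the block of 2, and $|J|=3$. So the three vectors have sum zero.

Each of these three involutions fixes pointwise a curve through a given point $x$ over $y$. It acts by $-1$ on the line bundle $\omega_X$ at the general point of that curve, and hence also on the fibre of $\omega_X$ at $x$. The product of the three involutions is the identity, but $(-1)^3\ne1$. This is a contradiction. ∎

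By Lemmas 2 and 4(c), **every good cover determines a Belyi map with passport $\lambda$**, up to isomorphism.

## 5. The surfaces $X_f$

By (3), (F4) and Kodaira vanishing, the auxiliary classes are very ample and have no higher cohomology. Given an admissible arrangement, call a choice of auxiliary divisors *general* if they are smooth, they avoid $u\cap v\cap w$, and $D$ has simple normal crossings away from $u\cap v\cap w$. This condition is open, and it can be met by Bertini's theorem.

Let $\mathcal S$ parametrize admissible arrangements of the first kind, together with equations of general auxiliary divisors. Let $\mathcal P_f$ be the same space for arrangements of the second kind. Each is an open subset of a vector bundle over a smooth irreducible variety.

Each of these spaces carries a flat projective family of $\lambda$-covers. Indeed, the centres of the successive blow-ups are étale over the base, and $F$ and the $R_c$ define line bundles on the resulting family of surfaces. So the construction of §4.2 applies.

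By Lemma 1, $\mathcal P_f\cap\mathcal S\ne\emptyset$.

Let $\mathcal P_f^\circ\subset\mathcal P_f$ be the dense open set where $V$ and $W$ are linearly independent. There $u\cap v\cap w=\emptyset$, because $\Pi_f$ has no base point. So the covers over $\mathcal P_f^\circ$ are smooth, and their Belyi map is $f$.

**Define $X_f$ to be the cover at any $\overline{\mathbb Q}$-point of $\mathcal P_f^\circ$.** Since $\mathcal P_f^\circ$ is connected, all its fibres have the same deformation type and the same canonical symplectic structure.

**Proposition 5.** *The surfaces $X_f$ with passport $\lambda$ are canonically symplectomorphic.*

*Proof.* Over $\mathcal S$, the curves $u,v,w$ are the graphs of $0,V,2V$, and $V$ has simple zeros. Near a triple point we may use $V$ as a coordinate on $\mathbb P^1$. So the family of covers over $\mathcal S$ is analytically a product near each singular point. By Lemma 4, all its singularities have type $\frac14(1,1)$.

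For each $f$, choose a holomorphic disc in $\mathcal P_f$ whose centre $s_f$ lies in $\mathcal S$ and whose other points lie in $\mathcal P_f^\circ$. The total space of the covers over this disc is finite and flat over a smooth threefold. Its canonical class is the pullback of a $\mathbb Q$-divisor on that threefold. It is therefore a $\mathbb Q$-Gorenstein smoothing.

Since $\mathcal S$ is irreducible, any two centres $s_f,s_{f'}$ lie on an irreducible curve in $\mathcal S$. A neighbourhood of an arc in its normalization is a disc containing points over both. Embed the families over these three discs by $|rK|$, with $r$ sufficiently large and divisible. Now apply (F1) and divide the forms by $r$. ∎

**Proposition 6.** *$X_f$ is simply connected.*

*Proof.* For a component $C$ of $D_\alpha$, let $\gamma_C$ be a meridian and put $p_C=p_\alpha$. Define
$$\Gamma=\pi_1(Y\setminus D)/\langle\!\langle\gamma_C^{p_C}:C\subset D\rangle\!\rangle,\qquad \Gamma_R=\pi_1(Y\setminus R)/\langle\!\langle\gamma_C^{p_C}:C\subset R\rangle\!\rangle .$$
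Then $\pi_1(X_f)$ is the kernel of the monodromy surjection $\Gamma\to G$.

*The group $\Gamma_R$ is trivial.* Let $s$ be one of the nine sections, and let $F_s$ be the root of the fibre over $x_s$. The curve $E_s$ comes from blowing up a transverse intersection of $s$ and $F_s$. So we can choose commuting meridians with $\gamma_{E_s}=\gamma_s\gamma_{F_s}$. These three elements are killed by three distinct primes, so $\gamma_s=1$.

The relation in a general fibre now gives $\gamma_S=1$. Hence $\Gamma_R$ is a quotient of the fundamental group of the complement of the marked fibres, which is $\pi_1(\mathbb P^1\setminus\{\text{marked points}\})$.

The marked fibres are reduced. So a loop around a marked point is conjugate to the meridian of each component of its fibre. Two such components have different primes, so the loop is trivial in $\Gamma_R$. Thus $\Gamma_R=1$.

*The map $\Gamma\to G$ is injective.* The kernel of $\Gamma\to\Gamma_R$ is the image of the kernel of $\pi_1(Y\setminus D)\to\pi_1(Y\setminus R)$. By (F2), $\Gamma$ is therefore abelian. Since $H_1(Y,\mathbb Z)=0$, we get
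$$\Gamma=\operatorname{coker}\Big(\Lambda\to\bigoplus_{C\subset D}\mathbb Z/p_C\Big),\qquad \zeta\mapsto(\zeta\cdot C)_C .$$

Fix $p$, and let $k$ be the number of components of $R$ with prime $p$. The $p$-part of the target has dimension $k+4+\dim G_p$. The first four auxiliary divisors of the block are congruent to $B_1,\dots,B_4$ modulo $p$. By $(*)$ and unimodularity, the map has rank at least $k+4$ modulo $p$.

So the $p$-part of $\Gamma$ has order at most $|G_p|$. Hence the surjection $\Gamma\to G$ is an isomorphism. ∎

## 6. The Belyi map is a deformation invariant

**Lemma 7.** *The Belyi map of a good cover $X\to Y$ depends only on the surface $X$.*

*Proof.* A general fibre of $Y\to\mathbb P^1$ is transverse to $D$ and meets every auxiliary divisor. The auxiliary vectors generate $G$. So $X\to\mathbb P^1$ has connected fibres $\Phi$, and $K_X\cdot\Phi=\kappa$.

Suppose that a different fibration of $X$ has connected fibres $\Phi'$ with $K_X\cdot\Phi'=\kappa$. Then $\Phi\cdot\Phi'\ge1$, and the Hodge index theorem gives
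$$2K_X^2\le K_X^2\,(\Phi+\Phi')^2\le4\kappa^2 .$$
This contradicts (5). So all structures of good cover on $X$ induce the same fibration.

Over a marked point, the multiplicities of the fibre components in $X$ are the primes of the colours in that fibre. There are at least two such primes, and they determine the type of the point. Over an unmarked point, all components have the same multiplicity. Hence the fibration determines $Z_1,Z_2,Z_3$. ∎

**Lemma 8.** *For a good cover, $G$ acts trivially on $\operatorname{Ext}^1(\Omega_X,\mathcal O_X)$.*

*Proof.* By Lemma 4, $X$ is locally given by $z_\alpha^{p_\alpha}=h_\alpha$. Let $\tilde D_\alpha$ be the Cartier divisor $z_\alpha=0$. The function $z_\alpha$ is unique up to a unit pulled back from $Y$. So there is an equivariant exact sequence
$$0\to\pi^*\Omega_Y\to\Omega_X\to\bigoplus_\alpha\mathcal O_X(-\tilde D_\alpha)\big|_{(p_\alpha-1)\tilde D_\alpha}\to0,$$
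in which the summand for $\alpha$ is generated by $dz_\alpha$. It gives an equivariant exact sequence
$$\bigoplus_\alpha H^0\Big(\pi^*\mathcal O_Y(D_\alpha)\big|_{(p_\alpha-1)\tilde D_\alpha}\Big)\to\operatorname{Ext}^1(\Omega_X,\mathcal O_X)\to H^1(\pi^*T_Y).$$

The nontrivial eigenspaces on the left are sums of groups $H^0(\mathcal O_{D_\alpha}(D_\alpha-L_\chi))$ with $\chi\ne1$. These vanish, because (4) and Kodaira vanishing give $H^0(Y,D_\alpha-L_\chi)=0$ and $H^1(Y,-L_\chi)=0$.

The nontrivial eigenspaces on the right are the groups $H^1(T_Y\otimes L_\chi^{-1})$ with $\chi\neq1$. They are dual to $H^1(K\otimes\Omega_Y\otimes L_\chi)$. The class $H=K+4A$ is very ample by (F4), so $\mathcal E=\Omega_Y(2H)$ is globally generated. We have
$$\Omega_Y\otimes L_\chi=\mathcal E\otimes\det\mathcal E\otimes\mathcal O_Y(L_\chi-7K-24A).$$
So these groups vanish by (4) and (F3). ∎

**Proposition 9.** *Let $\mathcal X\to T$ be a flat projective family of canonical surfaces over a smooth connected algebraic curve. If one fibre $X_0$ has the structure of a good cover, then every fibre does, and the Belyi maps of all fibres are isomorphic.*

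*Proof.* We may replace $T$ by a finite cover at any stage.

**Step 1: the action extends.** Since $H^0(T_{X_0})=0$, the surface $X_0$ has a universal formal deformation. By Lemma 8, the finite group $G$ acts trivially on the tangent space of its base, and hence on the base itself. So the action extends to the formal completion of $\mathcal X$ along $X_0$.

Consequently, the finite type $T$-scheme $\operatorname{Hom}(G,\operatorname{Aut}(\mathcal X/T))$ contains a curve that passes through the given action and dominates $T$. After a finite base change, the action therefore extends over a Zariski neighbourhood of $0$. It then extends over all of $T$, because $\mathcal X$ is its own relative canonical model.

Put $\mathcal Y=\mathcal X/G$. This is a normal Cohen–Macaulay threefold. Its fibres $Y_t=X_t/G$ are normal and have quotient singularities.

**Step 2: the branch divisors.** Take a general point of any curve in any fibre $X_t$. The morphism $\mathcal X\to T$ is smooth there. The stabilizer of the point fixes the curve pointwise and preserves $t$. In suitable local coordinates it therefore acts by
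$$(z_1,z_2,t)\mapsto(z_1,\zeta z_2,t).$$

It follows that $G$ acts faithfully on each fibre. It also follows that the reduced branch divisor of $\mathcal X\to\mathcal Y$ restricts to the *reduced* branch divisor of $X_t\to Y_t$, with the same local monodromies.

Every component of this branch divisor meets $Y_0$. So the branch divisor is $\sum\mathcal D_\alpha$, with the same labels as on $Y_0$. Write $D_{\alpha,t}$ for the restriction of $\mathcal D_\alpha$ to $Y_t$.

The pair $(Y_t,\sum(1-1/p_\alpha)D_{\alpha,t})$ is klt. On a smooth local uniformization of $Y_t$, the boundary therefore has multiplicity less than 2. Its coefficients are at least $\frac12$. Hence:

$(**)$ *At most three of the divisors $\mathcal D_\alpha$ pass through any point of $\mathcal Y$.*

Over a Zariski neighbourhood of $0$, both $\mathcal Y$ and the colour divisors $\mathcal D_c$ are smooth over $T$. After a further base change, the irreducible components $\mathcal C_\nu$ of the $\mathcal D_c$ correspond bijectively to the curves $C_\nu\subset Y_0$. Thus all but finitely many $Y_t$ are $\lambda$-surfaces.

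Every relation in $\Lambda$ among $K$, the $C_\nu$ and the $D_\alpha$ holds on the generic fibre. It therefore holds on $\mathcal Y$ modulo fibres.

**Step 3: the $\mathcal C_\nu$ and $K_{\mathcal Y}$ are Cartier.** Fix $y\in\mathcal Y$. Fibres are Cartier, so Step 2 gives a homomorphism to the local class group,
$$\operatorname{cl}:\Lambda\to\operatorname{Cl}(\mathcal O_{\mathcal Y,y}).$$
Let $p$ be a spare prime such that no divisor of its block contains $y$. Subtracting the first two divisors of the block gives
$$\operatorname{cl}(B_1-B_2+pU_p)=0 .$$

By $(**)$, this applies to at least two of the five spare primes attached to each class $U$. Taking $U=0$ gives $\operatorname{cl}(B_1-B_2)=0$. Taking $U=R_c$ then shows that $\operatorname{cl}(R_c)$ is killed by two distinct primes. So it is zero.

Thus $\mathcal D_c$ is Cartier, and hence Cohen–Macaulay. Its components are disjoint on the generic fibre, and by Step 2 they share no curve in any fibre. So they meet in at most finitely many points. By (F5), they are disjoint.

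Each $\mathcal C_\nu$ is therefore Cartier. These classes generate $\Lambda$, so $K_{\mathcal Y}$ is Cartier as well.

**Step 4: every $Y_t$ is smooth.** The singularities of $Y_t$ are Gorenstein quotient singularities, that is, rational double points. By simultaneous resolution, the minimal resolution $\tilde Y_t$ is a smooth deformation of a $\lambda$-surface. So it is rational, with Picard number $\operatorname{rk}\Lambda$.

The pullbacks of the Cartier divisors $C_{\nu,t}=\mathcal C_\nu|_{Y_t}$ have the same intersection matrix as the $C_\nu$. Hence they span $\operatorname{Pic}(\tilde Y_t)\otimes\mathbb Q$. An exceptional curve of the resolution would be orthogonal to all of them. So there is none.

**Step 5: every $Y_t$ is a $\lambda$-surface.** By Step 2, the divisor $\sum C_{\nu,t}$ is reduced. The limits in $Y_t$ of the marked fibres are therefore connected, reduced members of $|F|$ without common components. Since $F^2=0$ and $K\cdot F=-2$, they are distinct fibres of a ruling.

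For a ruled rational surface,
$$\rho(Y_t)=2+\sum_{\text{fibres}}(\text{number of components}-1).$$
As $\rho(Y_t)=\rho(Y_0)$, each vertical $C_{\nu,t}$ is irreducible, and so is each unmarked fibre.

Each horizontal $C_{\nu,t}$ consists of a section and possibly some vertical curves. By reducedness, these vertical curves can only be whole unmarked fibres. The limit of $S$ is disjoint from the limits of the other nine sections, since the intersection numbers are zero and there are no common components. A whole fibre in the limit of $S$ would meet the other nine, and a whole fibre in one of those would meet the limit of $S$. So no vertical curves occur.

All the $C_{\nu,t}$ are thus irreducible of arithmetic genus zero, hence smooth and rational. Therefore $Y_t$ is a $\lambda$-surface and $X_t\to Y_t$ is a good cover.

**Step 6: the Belyi map is constant.** Since $h^0(Y_t,F)=2$ for all $t$, the bases of the rulings form a $\mathbb P^1$-bundle over $T$. The marked points are disjoint sections of it. The $n+2$ points of $Z_1+Z_2+Z_3$ define a morphism $T\to M_{0,n+2}$.

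By Lemmas 2 and 4(c), every point of its image comes from a Belyi map of degree $n$. There are only finitely many such maps up to isomorphism. So the morphism is constant. ∎

## 7. Proofs of the theorems

**Proof of Theorem C.** Part 1 follows from Proposition 6, §4.2 and (5). Part 2 is Proposition 5.

For part 3, suppose first that $f\cong f'$. Then the connected spaces $\mathcal P_f^\circ$ and $\mathcal P_{f'}^\circ$ parametrize the same surfaces, so $X_f$ and $X_{f'}$ are deformation equivalent.

Conversely, suppose that $X_f$ and $X_{f'}$ are deformation equivalent. Then they lie in the same connected component of the Hilbert scheme of 5-canonically embedded canonical surfaces. So they are joined by a chain of families of canonical surfaces over smooth connected algebraic curves. Proposition 9 and Lemma 7 give $f\cong f'$.

For part 4, the blow-ups and the algebra $\bigoplus L_\chi^{-1}$ are defined by algebraic formulas in the parameters. Hence $(X_f)^\sigma$ is the cover attached to a point of $\mathcal P_{f^\sigma}^\circ$. ∎

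**Proof of Theorem B.** The Galois group acts faithfully on Belyi maps of genus zero. By a theorem of Lenstra, it does so already on plane trees [S]. Choose $f$ with $f^\sigma\not\cong f$. These two maps have the same passport, and $(X_f)^\sigma$ is a fibre over $\mathcal P^\circ_{f^\sigma}$. By Theorem C, the surface $X=X_f$ has the required properties. ∎

**Proof of Theorem A.** Divide the boundary of the box $[0,k]\times[0,1]^2$ into its $q=4k+2$ unit squares. This is a map on the oriented sphere with $2q$ edges and $q+2$ vertices, each of degree at most 4. Inside each square, attach a pendant edge at one of the four corners.

This gives $4^q$ maps. Each has $3q$ edges and $2q+2$ vertices. All vertex degrees are at most 8, and all faces have degree 6.

An orientation-preserving isomorphism between two of these maps restricts, after deleting the pendant edges, to an automorphism of the original map. There are at most $4q$ such automorphisms, since each is determined by the image of one oriented edge. So we obtain at least $4^q/(4q)$ isomorphism classes.

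Placing a white vertex at the midpoint of each edge turns these maps into dessins. They give pairwise non-isomorphic Belyi maps of degree $n=6q$ with $m\le8$.

The passport is determined by the numbers of vertices of degrees $1,\dots,8$, so at most $(2q+3)^8$ passports occur. For large $q$, some passport is therefore shared by at least
$$\frac{4^q}{4q\,(2q+3)^8}\ \ge\ 2^q$$
non-isomorphic Belyi maps.

Put $C=\max_{m\le8}C(m)$. Theorem C gives $2^q$ simply connected surfaces with ample canonical class and $K^2\le6Cq$, all canonically symplectomorphic and pairwise not deformation equivalent. Given $y$, take the largest $q\equiv2\pmod4$ with $6Cq\le y$. Then any $\varepsilon<(\log2)/(6C)$ works for large $y$. ∎

**Remark.** The constant $\varepsilon$ is very small, and we have not tried to optimize it. The construction does not decide whether the particular surfaces of [CW] are symplectomorphic.
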